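\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\operatorname{Pf}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{The half-space six-vertex model away from the boundary: a multi-point refined Littlewood identity and convergence to the half-space Airy process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact formula for the joint law of the heights of the stochastic six-vertex model on a half-quadrant, at any number of points of a row and at any distances from the boundary. The formula is a series of contour integrals, which we control by an electrostatic inequality that is uniform in the parameters of the model. We deduce that the six-vertex model, the half-line asymmetric simple exclusion process and the half-line KPZ equation converge to the half-space Airy process, in the sense of finite-dimensional distributions at positive distances from the boundary. This holds for every asymmetry, in the maximal current phase and across the whole critical window.
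\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a probabilistic problem that grew out of the refined Littlewood identity of Betea, Wheeler and Zinn-Justin \cite{bwz}:
\begin{multline}
\label{BWZ}
\sum_{\lambda'\ {\rm even}}\ \prod_{j\ {\rm even}}^{2n-\ell(\lambda)}(1-ut^{j-2})\,
b^{\rm el}_{\lambda}(t)P_{\lambda}(a_1,\dots,a_{2n};t)
\\
=\prod_{i<j}\frac{1-ta_ia_j}{a_i-a_j}\
\pf\left[\frac{(a_i-a_j)(1-u+(u-t)a_ia_j)}{(1-a_ia_j)(1-ta_ia_j)}\right].
\end{multline}
Here $P_\lambda$ is a Hall--Littlewood polynomial and $b^{\rm el}_\lambda$ is its coefficient in the ordinary Littlewood identity. At $u=t$ the right hand side is the partition function of off-diagonally symmetric alternating sign matrices. A Macdonald version was conjectured in \cite{bwz} and proved by Rains \cite{rai}; for recent Littlewood identities of spin Hall--Littlewood type, see \cite{fg,gk}.

After normalization, the left hand side of \eqref{BWZ} is the expectation of a function of $\ell(\lambda)$. Barraquand, Borodin, Corwin and Wheeler \cite{bbcw} recognized $\ell(\lambda)$ as the height of a stochastic six-vertex model on a half-quadrant, measured \emph{at the boundary}. They used the refined identity to prove GOE Tracy--Widom fluctuations for the current entering a half-line asymmetric simple exclusion process (ASEP). Limit laws at the boundary have since been obtained for the KPZ equation \cite{par,ims} and for ASEP with general boundary rates \cite{he}.

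At distances of order $({\rm time})^{2/3}$ from the boundary, all of these models are expected to converge to the \emph{half-space Airy process}, which interpolates between the boundary laws of Baik and Rains \cite{br} and the Airy$_2$ process. This is known for free-fermionic models \cite{si,bbcs,dy}. For the others, the results known to us give tightness \cite{bcd,ds}, or contour integrals whose asymptotics could only be taken formally \cite{bbc}. The obstruction is that the $k$-th term of the relevant series contains on the order of $k^2$ cross factors, which do not assemble into a Pfaffian. To our knowledge no limit law on this scale has been proved for the models above, even at a single point.

We prove the expected convergence for any number of points. Consider ASEP on $\{1,2,\dots\}$, initially empty, with jump rates $1$ to the right and $t<1$ to the left. Particles are injected at site $1$ at rate $\alpha$ and removed from it at rate $\gamma$. Let $N_y(\tau)$ be the number of particles to the right of site $y$ at time $\tau$. Fix $\xi_1>\dots>\xi_d>0$, and put $\epsilon=(16/((1-t)\tau))^{1/3}$ and $y_r=\lfloor 8\xi_r\epsilon^{-2}\rfloor$. If $\alpha-\gamma\geq(1-t)/2$, then
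\begin{align}
\label{ASEP-limit}
\lim_{\tau\to\infty}
\PP\left(N_{y_r}(\tau)\geq\frac{(1-t)\tau}{4}-\frac{y_r}{2}-\frac{s_r}{\epsilon},\ \ 1\leq r\leq d\right)
=\cF^{\varpi}(\xi;s).
\end{align}
The right hand side, defined in \eqref{F}, is the $d$-point distribution function of the half-space Airy process minus a parabola. The boundary parameter is $\varpi=0$ if $\alpha-\gamma=(1-t)/2$ and $\varpi=\infty$ otherwise. The same limit, with any $\varpi\in(-\infty,\infty]$, holds for the six-vertex model (Theorem \ref{thm:limit}), for ASEP with rates in the critical window (Corollary \ref{cor:asep}) and for the KPZ equation (Corollary \ref{cor:kpz}).

The proof has three ingredients. Firstly, we apply a product of Macdonald difference operators to the Littlewood kernel, and obtain a multi-point companion of \eqref{BWZ} (Theorem \ref{thm:exact}). Iterating such operators is the method of \cite{bc,bbc}. It was applied to two points of the full-space model by Dimitrov \cite{dim}, where the cross factors forced a restriction to small parameters. Secondly, we symmetrize the integrand so that a Frobenius elliptic determinant appears, as it does in periodic Schur measures \cite{bor07,ims}. Finally, we show that the repulsion contained in this determinant outweighs all of the cross factors, for every $t<1$ (Lemma \ref{lem:coulomb}). This inequality is the main new idea. Once it is available, the limit follows by dominated convergence.

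Section \ref{sec:model} defines the model and expresses its heights through difference operators. Section \ref{sec:exact} contains the exact formula and the inequality, and Section \ref{sec:limit} the asymptotic analysis. ASEP and the KPZ equation are treated in Section \ref{sec:degen}.

We write $(z;t)_\infty=\prod_{j\geq0}(1-t^jz)$ and $\hbar=\log(1/t)$, and follow \cite{mac} for symmetric functions. The letter $C$ denotes positive constants whose value may change from line to line.

\section{Six-vertex model on a half-quadrant and Macdonald difference operators}
\label{sec:model}

The results of this section are a reformulation of the correspondence between the six-vertex model and half-space Hall--Littlewood processes, due to \cite{bbcw} for $b=c=1$ and to \cite{he} in general. We give a short proof in the form that we need.

\subsection{Bulk and corner vertices}

Fix $t,a_1,\dots,a_n\in[0,1)$, $b\in[0,1]$ and $c\geq0$. The lattice has a vertex in column $i$ and row $j$ for each $1\leq i\leq j\leq n$. Every edge is occupied ($1$) or empty ($0$), and an occupied edge enters each row from the left.

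A \emph{bulk vertex} ($i<j$) has inputs on the left and bottom, and outputs on the top and right. It conserves the number of occupied edges. Put $z=a_ia_j$. A lone path arriving from the left goes straight with probability $\frac{1-z}{1-tz}$, and a lone path arriving from below goes straight with probability $t\frac{1-z}{1-tz}$. Otherwise the path turns.

A \emph{corner vertex} ($i=j$) has one input on the left and one output on the top. It changes $1$ to $0$ with probability $\omega(a_i)$ and $0$ to $1$ with probability $bc\,\omega(a_i)$, where
\begin{align*}
\omega(a)=\frac{1-a^2}{(1-ba)(1+ca)}.
\end{align*}
We assume that both probabilities are at most $1$. The case $b=c=1$, in which a corner always changes the state, is the one related to \eqref{BWZ}.

Let $\sigma_i\in\{0,1\}$ be the state of the edge leaving the top of column $i$. The \emph{height function} is $h(x)=\sigma_1+\dots+\sigma_x$. It is measured at distance $n-x$ from the boundary.

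Let $\check R(z)$ be the matrix of a bulk vertex, from (left, bottom) to (top, right), and let $K(a)$ be the matrix of a corner vertex, acting on the second factor. These are the standard stochastic solutions of the Yang--Baxter equation and of the reflection equation \cite{skl,he}
\begin{align*}
\check R(a'/a)K(a')\check R(aa')K(a)=K(a)\check R(aa')K(a')\check R(a'/a).
\end{align*}

\subsection{Partition functions}

We normalize the probabilities by a Littlewood kernel, putting
\begin{align*}
\Phi(a_1,\dots,a_n)=\prod_{i=1}^n\frac1{\omega(a_i)}\prod_{i<j}\frac{1-ta_ia_j}{1-a_ia_j},
\qquad
F_\sigma(a_1,\dots,a_n)=\Phi\cdot\PP(\sigma).
\end{align*}
Let $\mathsf s_i$ exchange $a_i$ and $a_{i+1}$, and let $\mathsf T_i=t+\frac{a_i-ta_{i+1}}{a_i-a_{i+1}}(\mathsf s_i-1)$ be the Demazure--Lusztig operator.

\begin{lem}
\label{lem:prop}
The functions $F_\sigma$ have the following properties.
\begin{enumerate}[label=\bf\arabic*.]
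\item They are holomorphic for $|a_i|<1$, and their sum is $\Phi$.
\item If $\sigma_i=\sigma_{i+1}$, then $F_\sigma$ is symmetric in $a_i,a_{i+1}$. For the other values of $(\sigma_i,\sigma_{i+1})$ one has $F_{\dots10\dots}=\mathsf T_iF_{\dots01\dots}$.
\item $F_{0,\sigma'}(a_1,\dots,a_n)=F_{\sigma'}(a_2,\dots,a_n)$, and $F_{1,\sigma'}$ vanishes at $a_1=0$.
\end{enumerate}
\end{lem}

\begin{proof}
\ 
\begin{enumerate}[label=\bf\arabic*.]
\item The kernel $\Phi$ clears the denominator of every vertex, leaving only the denominators $1-a_ia_j$, $i\leq j$.
\item Attach $\check R(z)$, with $z=a_{i+1}/a_i$, to the tops of columns $i$ and $i+1$. Move it down by the Yang--Baxter equation, through the two corners by the reflection equation, and then left along rows $i$ and $i+1$. It emerges on two occupied edges with weight $1$, and the parameters $a_i,a_{i+1}$ have been exchanged. This gives the symmetry, and also
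\[
\mathsf s_iF_{\dots01\dots}=\frac{1-z}{1-tz}F_{\dots10\dots}+\frac{1-t}{1-tz}F_{\dots01\dots},
\]
which is the stated relation.
\item Every vertex of the first column receives a path from the left, so the column stays occupied once it is occupied. Thus $\sigma_1=0$ exactly when the first corner absorbs its path and all other paths cross the column. This has probability $\Phi(a_2,\dots,a_n)/\Phi(a_1,\dots,a_n)$, and what remains is the model of size $n-1$. A configuration with $\sigma_1=1$ has a factor $1-\omega(a_1)$ or $(1-t)a_1a_j/(1-ta_1a_j)$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Action of the difference operators}

From now on $t>0$, unless stated otherwise. Let $\mathsf N_i$ be the operator that sets $a_i=0$. For $0\leq x\leq n$ and $L\in\mathbb Z$, define
\begin{align}
\label{O}
\cO_{x,L}=\frac{\det_{1\leq i,j\leq x}\big[a_i^{j-1}(1+\zeta t^{j-1}\mathsf N_i)\big]}
{(-\zeta;t)_\infty\,\det_{1\leq i,j\leq x}\big[a_i^{j-1}\big]},
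\qquad \zeta=t^{L+1/2-x}.
\end{align}
This operator preserves degree. It acts continuously on holomorphic functions on a polydisc that are symmetric in $a_1,\dots,a_x$. Up to normalization, it is the generating series of Macdonald difference operators at $q=0$. By \cite[Chapter VI, Sections 3 and 4]{mac}, it multiplies $P_\lambda(a_1,\dots,a_x;t)$ by
\begin{align*}
\phi_L(\ell(\lambda)),\qquad\text{where}\quad
\phi_L(h)=\frac{1}{(-t^{L+1/2-h};t)_\infty}.
\end{align*}
The function $\phi_L$ is a smoothed indicator of the event $h\leq L$.

\begin{lem}
\label{lem:operators}
For $x_1\leq\dots\leq x_d\leq n$ and $L_1,\dots,L_d\in\mathbb Z$,
\begin{align*}
\EE\prod_{r=1}^d\phi_{L_r}(h(x_r))=\Phi^{-1}\,\cO_{x_1,L_1}\cdots\cO_{x_d,L_d}\Phi .
\end{align*}
\end{lem}

\begin{proof}
Fix $x$, $k$ and $\sigma'=(\sigma_{x+1},\dots,\sigma_n)$. Let $F^{(k)}$ be the sum of the $F_\sigma$ with this $\sigma'$ and with $h(x)=k$, and let $f=F_{0^{x-k}1^k\sigma'}$. By property {\bf 2}, $f$ is invariant under $S_{x-k}\times S_k$, and $F^{(k)}=\sum\mathsf T_wf$, summed over minimal coset representatives. The standard formula for the Hecke symmetrizer,
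\[
\sum_{w\in S_x}\mathsf T_wf=\sum_{w\in S_x}w\Big(f\prod_{i<j}\frac{a_j-ta_i}{a_j-a_i}\Big),
\]
therefore gives
\begin{align*}
F^{(k)}=\sum_{w\in S_x/(S_{x-k}\times S_k)}w\Big(f\prod_{i\leq x-k<j\leq x}\frac{a_j-ta_i}{a_j-a_i}\Big).
\end{align*}
By property {\bf 3}, $f$ does not depend on $a_1,\dots,a_{x-k}$ and is divisible by $a_{x-k+1}\cdots a_x$. It thus expands in the polynomials $P_\lambda(a_{x-k+1},\dots,a_x;t)$ with $\ell(\lambda)=k$. The coset sum turns each of these into $P_\lambda(a_1,\dots,a_x;t)$, by \cite[III (2.2)]{mac}. Hence $\cO_{x,L}F^{(k)}=\phi_L(k)F^{(k)}$.

For $r'>r$, the height $h(x_{r'})$ depends on $\sigma_1,\dots,\sigma_{x_r}$ only through $h(x_r)$. We can therefore apply this eigenvalue relation to $\Phi=\sum_\sigma F_\sigma$ for $r=d,d-1,\dots,1$ in turn.
\end{proof}

\section{Multi-point refinement of the Littlewood identity}
\label{sec:exact}

In this section we turn Lemma \ref{lem:operators} into a series of contour integrals. We state the formula first, then prove the inequality which makes it converge, and then derive it.

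\subsection{Statement of the formula}

Given $\kk=(k_1,\dots,k_d)\in\mathbb Z_{\geq0}^d$, introduce variables $w_{r,i}$ and $v_{r,i}$ for $1\leq i\leq k_r$. We order them as $w_{1,1}\prec v_{1,1}\prec w_{1,2}\prec v_{1,2}\prec\cdots\prec v_{d,k_d}$. A generic variable $z$ has a \emph{group} $r(z)$ and a \emph{charge} $e(z)$, which is $+1$ for a $w$ and $-1$ for a $v$. Put
\begin{align*}
\mu_r(m)=\sum_{i=1}^{k_r}(w_{r,i}^m-v_{r,i}^m),\qquad
\mu(m)=\sum_{r=1}^d\mu_r(m),\qquad
\Theta(z)=\frac{\sum_{j\in\mathbb Z}t^{j^2/2}z^j}{\sum_{j\in\mathbb Z}t^{j^2/2}}.
\end{align*}
Let $\Delta$ be the Cauchy determinant $\det[1/(1-w/v)]$ in all the variables, and $\Delta_r$ the same determinant in the variables of group $r$. Thus
\begin{align}
\label{cauchy}
\Delta=\prod_{r,i}(-v_{r,i})\prod_{z\prec z'}(z-z')^{e(z)e(z')}.
\end{align}
For a complex parameter $\lambda$ with $|\lambda|\leq1$, define the \emph{interaction}
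\begin{align}
\label{I}
\cI_\lambda=\Delta\prod_{r=1}^d\left[\Delta_r\,\Theta\Big(\prod_{i=1}^{k_r}\frac{w_{r,i}}{v_{r,i}}\Big)\right]
\exp\left(\sum_{m\geq1}\frac{\frac12\lambda^m\mu(m)^2-t^m\sum_{r\leq r'}\mu_r(m)\mu_{r'}(-m)}{m(1-t^m)}\right).
\end{align}
The one-variable weights are
\begin{align*}
G_r(z)=z^{L_r+1}\,\frac{\prod_{j\leq x_r}(1-a_j/z)}{\prod_{j\leq n}(1-a_jz)}\,J(z),
\qquad
J(z)=\frac{(bz;t)_\infty(-cz;t)_\infty}{(z^2;t)_\infty^{1/2}} .
\end{align*}
Let $\eta=\hbar/(2d^2)$. A \emph{narrow annulus} is a set $Re^{-\eta}<|z|<R$ with $R\leq1$. We call $\gamma_1,\dots,\gamma_{2d}$ \emph{admissible} if they are disjoint, positively oriented curves in one narrow annulus, each a Lipschitz graph in polar coordinates, and numbered from the inside out. We also require that all $a_j$ lie inside $\gamma_1$ and that $-1/c$ lies outside $\gamma_{2d}$. With $w_{r,i}\in\gamma_{2r-1}$ and $v_{r,i}\in\gamma_{2r}$, write
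\begin{align*}
\mathcal S[\,\cdot\,]=\sum_{\kk}\frac{(-1)^{k_1+\dots+k_d}}{(k_1!\cdots k_d!)^2}\oint\cdots\oint[\,\cdot\,]\prod_z\frac{dz}{2\pi\ii z}.
\end{align*}

\begin{thm}
\label{thm:exact}
Let $x_1\leq\dots\leq x_d\leq n$ and $L_1,\dots,L_d\in\mathbb Z$. For any admissible contours,
\begin{align}
\label{exact}
\EE\prod_{r=1}^d\frac1{(-t^{L_r+1/2-h(x_r)};t)_\infty}
=\mathcal S\Big[\,\cI_1\prod_zG_{r(z)}(z)^{e(z)}\Big],
\end{align}
and the series converges absolutely.
\end{thm}

\subsection{An electrostatic inequality}

Each $\mu(m)$ may be as large as the number of variables, so the exponent in \eqref{I} is a priori quadratic in $\kk$. Nevertheless, the interaction is bounded by a product of one-variable factors.

\begin{lem}
\label{lem:coulomb}
Suppose that each variable $z$ is the centre of a closed disc of radius $\rho(z)$, that all the discs lie in one narrow annulus, and that discs of opposite charge are disjoint. Then for $|\lambda|\leq1$,
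\begin{align*}
|\cI_\lambda|\leq\prod_z\rho(z)^{-1}.
\end{align*}
\end{lem}

\begin{proof}
Dividing all variables by $R$ replaces $\lambda$ by $\lambda R^2$, so we may take $R=1$.

\smallskip\noindent{\bf 1.} \emph{Smearing the charges.} Following Onsager \cite{ons}, spread each charge uniformly over the boundary of its disc. Let $\nu_r$ be the signed measure obtained from group $r$, and let $\nu=\sum_r\nu_r$. These measures have total mass zero. Write $E(\nu)=\iint\log|z-z'|^{-1}\,d\nu\,d\nu$.

A single circle has energy $\log\rho(z)^{-1}$. The mutual energy of two circles is at most $\log|z-z'|^{-1}$, with equality when the discs are disjoint. By \eqref{cauchy}, it follows that
\begin{align}
\label{onsager}
|\Delta|\leq e^{-E(\nu)/2}\prod_z\rho(z)^{-1/2},
\qquad
|\Delta_r|\leq e^{-E(\nu_r)/2}\prod_{r(z)=r}\rho(z)^{-1/2}.
\end{align}

\smallskip\noindent{\bf 2.} \emph{A lower bound for the energy.} Put $\Lambda_r=\log\prod_i|w_{r,i}/v_{r,i}|$ and $\chi_r(m)=\mu_r(-m)-\overline{\mu_r(m)}$. We claim that
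\begin{align}
\label{energy}
E(\nu_r)\geq\frac{\Lambda_r^2}{\eta}+\sum_{m\geq1}\frac1m\left(|\mu_r(m)|^2+\frac{|\chi_r(m)|^2}{e^{2m\eta}-1}\right).
\end{align}
Indeed $E(\nu_r)=\frac1{2\pi}\int_{\mathbb C}|\nabla U|^2$, where $U$ is the logarithmic potential of $\nu_r$. By the mean value property,
\begin{align*}
U(z)=\Re\sum_{m\geq1}\frac{\mu_r(m)}{mz^m}\quad(|z|\geq1),
\qquad
U(z)=-\Lambda_r+\Re\sum_{m\geq1}\frac{\mu_r(-m)z^m}{m}\quad(|z|\leq e^{-\eta}).
\end{align*}
The Dirichlet integral does not increase if we replace $U$, within the annulus, by the harmonic function with the same boundary values. After this replacement the Fourier modes separate. The constant mode contributes $\Lambda_r^2/\eta$. The $m$-th mode has amplitudes $A=\overline{\mu_r(m)}/m$ and $B=e^{-m\eta}\mu_r(-m)/m$ on the outer and inner circles, and it contributes
\begin{align*}
\frac m2\left(|A|^2+|B|^2+\frac{(|A|^2+|B|^2)\cosh m\eta-2\Re A\bar B}{\sinh m\eta}\right).
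\end{align*}
This simplifies to the $m$-th term of \eqref{energy}. The same argument applied to $\nu$ gives $E(\nu)\geq\sum_m|\mu(m)|^2/m$.

\smallskip\noindent{\bf 3.} \emph{The remaining factors.} The exponent in \eqref{I} equals
\begin{align}
\label{split}
\sum_{m\geq1}\frac{\lambda^m\mu(m)^2}{2m}+\sum_{m\geq1}\frac{Q_m}{m(e^{m\hbar}-1)},
\qquad
Q_m=\tfrac12\lambda^m\mu(m)^2-\sum_{r\leq r'}\mu_r(m)\mu_{r'}(-m).
\end{align}
The first sum has real part at most $E(\nu)/2$. For the second, we use
\[
\Re\sum_{r\leq r'}\mu_r(m)\overline{\mu_{r'}(m)}=\tfrac12|\mu(m)|^2+\tfrac12\sum_r|\mu_r(m)|^2 .
\]
The first term on the right absorbs $\frac12\lambda^m\mu(m)^2$. Completing the square gives
\begin{align*}
\Re Q_m\leq-\frac12\sum_r|\mu_r(m)|^2+\sum_{r,r'}|\mu_r(m)||\chi_{r'}(m)|
\leq\frac{d^2}2\sum_r|\chi_r(m)|^2 .
\end{align*}
Since $\hbar=2d^2\eta$, we have $e^{m\hbar}-1\geq d^2(e^{2m\eta}-1)$.

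Finally, by Poisson summation the sum $\sum_je^{-\hbar(j-y)^2/2}$ is largest at $y=0$. Hence
\begin{align}
\label{theta}
|\Theta(z)|\leq\Theta(|z|)\leq\exp\big((\log|z|)^2/2\hbar\big),
\end{align}
and the $r$-th theta factor is at most $e^{\Lambda_r^2/2\eta}$. By \eqref{energy}, the theta factors and the second sum in \eqref{split} together contribute at most $\prod_re^{E(\nu_r)/2}$. All the energies now cancel against \eqref{onsager}.
\end{proof}

\subsection{A single difference operator}

The next lemma is a Fredholm form of the refined Cauchy identity of \cite{war,bwz}. It underlies the matching of Macdonald and Schur measures in \cite{bor18}.

\begin{lem}
\label{lem:one}
Let $f$ be holomorphic and non-zero near the disc $|z|\leq R$, with $f(0)=1$, and let $F=f(a_1)\cdots f(a_x)$. Put
\begin{align*}
g(z)=\prod_{j\geq0}f(t^jz),\qquad H(z)=z^{L+1}\prod_{j\leq x}(1-a_j/z),\qquad
S(z)=\sum_{j\in\mathbb Z}\frac{z^j}{1+t^{j+1/2}}.
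\end{align*}
Integrating over circles with $\max|a_j|<|w|<|v|<R$ and $|w/v|>t$, one has
\begin{align*}
\frac{\cO_{x,L}F}{F}=\sum_{k\geq0}\frac{(-1)^k}{k!^2}\oint\cdots\oint
\det\left[\frac1{1-w_i/v_j}\right]\det\big[S(w_i/v_j)\big]
\prod_{i=1}^k\frac{H(w_i)g(w_i)}{H(v_i)g(v_i)}\frac{dw_i}{2\pi\ii w_i}\frac{dv_i}{2\pi\ii v_i}.
\end{align*}
\end{lem}

\begin{proof}
By continuity we may assume that the $a_j$ are distinct. We work in the Hardy space of the disc of radius $R$. Define $(M\varphi)(z)=\varphi(z)+\zeta\varphi(tz)$, with $\zeta$ as in \eqref{O}. Then $M-1$ is trace class and $\det M=(-\zeta;t)_\infty$.

Let $\Pi$ be the projection onto the span of $g,zg,\dots,z^{x-1}g$, along the functions that vanish at $a_1,\dots,a_x$. Let $\Pi'=1-\Pi$. Since $g(tz)=g(z)/f(z)$,
\begin{align*}
\det(M\Pi+\Pi')=\frac{\det[(M z^{j-1}g)(a_i)]}{\det[a_i^{j-1}g(a_i)]}
=\frac{\det[a_i^{j-1}(1+\zeta t^{j-1}/f(a_i))]}{\det[a_i^{j-1}]}
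=(-\zeta;t)_\infty\frac{\cO_{x,L}F}{F}.
\end{align*}
Now $M\Pi+\Pi'=M(1-D\Pi')$, where $D=1-M^{-1}$ multiplies $z^m$ by $D_m=\zeta t^m/(1+\zeta t^m)$. Therefore $\cO_{x,L}F/F=\det(1-D\Pi')$.

Write $\tilde g(z)=g(z)\prod_{j\leq x}(z-a_j)$. By Lagrange interpolation, the coefficient of $z^m$ in $\Pi'z^{m'}$ is
\begin{align*}
\oint\!\!\oint\frac{\tilde g(w)}{\tilde g(v)}\frac{w^{-m}v^{m'}}{1-w/v}\frac{dw}{2\pi\ii w}\frac{dv}{2\pi\ii v}.
\end{align*}
This integral vanishes for $m<0$, so in the expansion of $\det(1-D\Pi')$ into principal minors the indices may run over $\mathbb Z$. We sum them using
\[
\sum_{m\in\mathbb Z}D_m(v/w)^m=(w/v)^{L+1-x}S(w/v).
\]
The $k$-th term becomes $(-1)^k/k!$ times the stated integral, with $\prod_iS(w_i/v_i)$ in place of the second determinant. The rest of the integrand is antisymmetric in the $v_i$, so this product can be replaced by $\det[S(w_i/v_j)]/k!$.
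\end{proof}

By Ramanujan's ${}_1\psi_1$ summation,
\[
S(z)=\frac{(t;t)_\infty^2\,\Theta(z)}{(z;t)_\infty(t/z;t)_\infty}.
\]
Frobenius's elliptic Cauchy determinant \cite{fro} then reads, for the variables of group $r$,
\begin{align}
\label{frob}
\det\big[S(w_{r,i}/v_{r,j})\big]=\Delta_r\,\Theta\Big(\prod_i\frac{w_{r,i}}{v_{r,i}}\Big)
\exp\left(-\sum_{m\geq1}\frac{t^m\mu_r(m)\mu_r(-m)}{m(1-t^m)}\right).
\end{align}

\subsection{Proof of equation \eqref{exact}}

We first take the contours to be circles in a narrow annulus with $R<\min(1,1/c)$, and the $a_j$ to be complex numbers close to $0$. Let $p_m=\sum_{j\leq n}a_j^m$. For a function $F$ of the $p_m$, let $F^+$ be the result of the substitution $p_m\mapsto p_m+\mu(m)/(1-t^m)$. Let $H_r$ be the function $H$ of Lemma \ref{lem:one} for $(x_r,L_r)$. We claim that
\begin{align}
\label{iterate}
\cO_{x_1,L_1}\cdots\cO_{x_d,L_d}F=\mathcal S\Big[\,\cI_0\,F^+\prod_zH_{r(z)}(z)^{e(z)}\Big]
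\end{align}
holds for exponentials, for polynomials, and finally for $F=\Phi$.

\subsubsection{Exponentials and polynomials}

Let $F=\exp(\sum_{m\leq M}u_mp_m)$, which is a product of functions of the single variables $a_j$. Apply Lemma \ref{lem:one} for $r=d,d-1,\dots,1$. Step $r'$ multiplies the function of $a_j$, for each $j\leq x_{r'}$, by $\exp(-\sum_ma_j^m\mu_{r'}(-m)/m)$. This factor is holomorphic and non-zero inside $\gamma_{2r'-1}$, so the lemma applies again. At each later step $r<r'$, the factor contributes through $g$ the cross term
\begin{align*}
\exp\left(-\sum_{m\geq1}\frac{\mu_r(m)\mu_{r'}(-m)}{m(1-t^m)}\right).
\end{align*}
Write $\frac1{1-t^m}=1+\frac{t^m}{1-t^m}$. By \eqref{cauchy}, the first part of these cross terms combines with one copy of each $\Delta_r$ to give $\Delta$. The second part and \eqref{frob} give the rest of $\cI_0$. The original function $F$ contributes $F^+$.

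By Lemma \ref{lem:coulomb}, the term $\kk$ is bounded by $C^{k_1+\dots+k_d}/\prod_rk_r!^2$, locally uniformly in the $u_m$ and the $a_j$. This justifies rearranging the iterated series, and proves \eqref{iterate} for exponentials. It also allows us to differentiate at $u=0$, which proves \eqref{iterate} for every polynomial in the $p_m$.

\subsubsection{The Littlewood kernel}

In terms of power sums,
\begin{align*}
\log\Phi=\sum_{m\geq1}\frac1m\left(\frac{1-t^m}2p_m^2+\frac{1+t^m}2p_{2m}-\big(b^m+(-c)^m\big)p_m\right).
\end{align*}
For $\Phi_\lambda=\Phi(\lambda a_1,\dots,\lambda a_n)$ this gives
\begin{align*}
\cI_0\,\Phi_\lambda^+=\Phi_\lambda\,\cI_{\lambda^2}\prod_z\left(\frac{J(\lambda z)}{\prod_j(1-\lambda^2a_jz)}\right)^{e(z)}.
\end{align*}
By Lemma \ref{lem:coulomb}, the right hand side of \eqref{iterate} with $F=\Phi_\lambda$ converges uniformly for $|\lambda|\leq1$. Both sides are thus holomorphic for $|\lambda|<1$ and continuous on the closed disc. Their Taylor coefficients agree, by the polynomial case. Setting $\lambda=1$ and using Lemma \ref{lem:operators}, we obtain \eqref{exact} for circles and small $a_j$.

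\subsubsection{General contours}

Deform the circles to any admissible contours, by interpolating the logarithms of the radii linearly. The curves stay disjoint and within a narrow annulus, and $-1/c$ stays outside them. No singularity is crossed, so every term is unchanged.

By Lemma \ref{lem:coulomb}, the series converges locally uniformly for all $a_j$ inside $\gamma_1$. The left hand side of \eqref{exact} is a rational function with no poles in this domain. Theorem \ref{thm:exact} follows by analytic continuation. \qed

\section{Convergence to the half-space Airy process}
\label{sec:limit}

We now take $a_1=\dots=a_n=a$ and let $n\to\infty$. The estimates will be uniform as $a\to1$ and as $t\to1$, so that the results for ASEP and the KPZ equation require no further analysis.

\subsection{The limiting distribution}

Fix $\varpi\in(-\infty,\infty]$, $\xi_1>\dots>\xi_d>0$ and $s_1,\dots,s_d\in\mathbb R$. Put $\varpi_-=\max(0,-\varpi)$. Choose $\delta_1>\dots>\delta_{2d}>0$ with $\delta_{2r-1}>\xi_r>\delta_{2r}$, and let $\Gamma_j$ be the upward contour
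\[
\Re Z=\delta_j+\varpi_-(1-|\Im Z|)_+ .
\]
We use variables $W_{r,i}\in\Gamma_{2r-1}$ and $V_{r,i}\in\Gamma_{2r}$, with order and charges as before. With $f_r(Z)=Z^3/3-\xi_rZ^2-s_rZ$, define
\begin{multline}
\label{F}
\cF^\varpi(\xi;s)=\sum_{\kk}\frac{(-1)^{k_1+\dots+k_d}}{(k_1!\cdots k_d!)^2}\int\cdots\int
\prod_{r=1}^d\det\left[\frac1{W_{r,i}-V_{r,j}}\right]
\prod_{Z\prec Z'}\left(\frac{Z-Z'}{Z+Z'}\right)^{e(Z)e(Z')}
\\ \times
\prod_{r,i}\frac{W_{r,i}+\varpi}{V_{r,i}+\varpi}\,\frac{e^{f_r(W_{r,i})-f_r(V_{r,i})}}{2W_{r,i}}
\prod_Z\frac{dZ}{2\pi\ii}.
\end{multline}
For $\varpi=\infty$ the factors containing $\varpi$ are omitted. The bound \eqref{dominate} below passes to the limit. It shows that the series converges absolutely and is continuous in $s$.

\begin{rmk}
Let us put \eqref{F} into a more familiar form when $\varpi>-\xi_d$. The contours can then be taken to be vertical lines, with $\delta_{2d}>-\varpi$. Replace each determinant by $k_r!\prod_i(W_{r,i}-V_{r,i})^{-1}$, and write
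\[
\frac{e^{-s_r(W-V)}}{W-V}=\int_{s_r}^\infty e^{-x(W-V)}dx .
\]
The product over $Z\prec Z'$ is Schur's Pfaffian in the variables $e(Z)Z$. Hence $\cF^\varpi$ is the Fredholm Pfaffian on $\{(r,x):x>s_r\}$ of the kernel
\begin{gather*}
\mathsf K_{11}=\iint\frac{W-W'}{W+W'}\mathsf A(W)\mathsf A'(W'),\quad
\mathsf K_{12}=\iint\frac{W+V'}{W-V'}\mathsf A(W)\mathsf B'(V'),\quad
\mathsf K_{22}=\iint\frac{V-V'}{V+V'}\mathsf B(V)\mathsf B'(V'),
\\
\mathsf A(W)=\frac{W+\varpi}{2W}e^{W^3/3-\xi_rW^2-xW}\frac{dW}{2\pi\ii},\qquad
\mathsf B(V)=\frac{e^{-V^3/3+\xi_rV^2+xV}}{V+\varpi}\frac{dV}{2\pi\ii},
\end{gather*}
where primes refer to the second argument $(r',x')$. The substitutions $W=\xi_r+z$, $V=\xi_r-z$ and $x\mapsto x-\xi_r^2$ give, up to conjugation, the crossover kernel of \cite{bbcs}. The extra terms of that kernel are the residues collected in moving the contours. Our proofs use only the definition \eqref{F}. They include the free-fermionic case $t=0$, so they show directly that the limit is the same as for the totally asymmetric model.
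\end{rmk}

\subsection{The limit theorem}

Put
\begin{align*}
p=\frac a{1+a},\qquad\varsigma=1-2p=\frac{1-a}{1+a},\qquad\epsilon=\big(n\varsigma p(1-p)\big)^{-1/3}.
\end{align*}

\begin{thm}
\label{thm:limit}
Consider a sequence of models with $t\in[0,1)$ and $a$ bounded away from $0$, such that
\begin{align}
\label{hyp}
\epsilon=o(1-t),\qquad|1-b|+|1-c|=O(1-t),\qquad\frac{1-c}\epsilon\to\varpi\in(-\infty,\infty].
\end{align}
Let $y_r$ be integers with $\frac12p(1-p)\epsilon^2y_r\to\xi_r$, where $\xi_1>\dots>\xi_d>0$. Then
\begin{align*}
\PP\left(h(n-y_r)\leq(2n-y_r)p+\frac{\log(1-t)}{\hbar}+\frac{s_r}\epsilon,\ \ 1\leq r\leq d\right)\longrightarrow\cF^\varpi(\xi;s).
\end{align*}
\end{thm}

For fixed $t$ and $a$, the first two conditions in \eqref{hyp} follow from $n\to\infty$ and the third, and the term $\log(1-t)/\hbar$ is negligible. At $t=0$ this term is read as $0$.

The law of a finite model is continuous in $t$, so in the proof we may replace $t=0$ by a sufficiently small positive value. We apply Theorem \ref{thm:exact} with $x_r=n-y_r$ and $L_r=\lfloor(2n-y_r)p+s_r/\epsilon\rfloor$. Write
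\begin{align*}
G_r=G_r^\circ J,\qquad G_r^\circ(z)=z^{L_r+1}(1-a/z)^{n-y_r}(1-az)^{-n}.
\end{align*}
Each group is neutral, so we are free to multiply $G_r$ by a constant. All estimates below hold far enough along the sequence, and locally uniformly in $s$.

\subsubsection{Choice of contours}

Write $z=-e^{-\ell+\ii\vartheta}$ with $|\vartheta|\leq\pi$, and define
\begin{align*}
\psi(\vartheta)=\frac{|1+ae^{\ii\vartheta}|^2}{(1+a)^2}=1-4p(1-p)\sin^2\frac\vartheta2,
\qquad
\kappa=\frac{\psi\log(1/\psi)}{1-\psi},
\end{align*}
with $\kappa=1$ at $\psi=1$. These functions satisfy
\begin{align}
\label{kappa}
\varsigma^2\leq\psi\leq\kappa\leq\sqrt\psi,\qquad
\kappa/\psi\leq1+\log(1/\psi),\qquad
\log(1/\psi)\geq\vartheta^2/C .
\end{align}
Since $|\psi'|\leq C\sqrt\psi$, the function $\kappa$ is Lipschitz in $\vartheta$, uniformly in $a$. Let $\gamma_j$ be the curve $\ell=\ell_j(\vartheta)$, where
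\begin{align*}
\ell_j(\vartheta)=\epsilon\big(\delta_j\kappa(\vartheta)+\varpi_-(1-|\vartheta|/\epsilon)_+\big).
\end{align*}

These contours are admissible. They lie in a narrow annulus with $R=1$, because $\epsilon=o(\hbar)$. They enclose $a$, because $\ell_j(\pi)\leq C\epsilon\varsigma$. The point $-1/c$ lies outside them at distance at least $\epsilon/C$, by the definition of $\varpi_-$.

The $\ell_j$ are uniformly Lipschitz, and both they and their differences are comparable to $\epsilon\kappa$. So Lemma \ref{lem:coulomb} applies with $\rho(z)=\epsilon\kappa/C$, and gives
\begin{align}
\label{Ibound}
|\cI_1|\leq\prod_z\frac C{\epsilon\psi}.
\end{align}

\subsubsection{Decay along the contours}

Put $A=(1+a^2)\cosh\ell+2a\cos\vartheta$ and $B=(1-a^2)\sinh\ell$. Then $|1-a/z|^2=e^\ell(A-B)$ and $|1-az|^2=e^{-\ell}(A+B)$. Dropping the index $r$, we obtain
\begin{align*}
\log|G^\circ(z)|=\Big(n-\frac y2-L-1\Big)\ell-\Big(n-\frac y2\Big)\artanh\frac BA-\frac y4\log(A^2-B^2).
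\end{align*}
By \eqref{kappa}, on the contours $\ell^2/\psi=O(\epsilon^2)$ and $\varsigma\ell/\psi=O(\epsilon)$. Therefore
\[
A=(1+a)^2\psi\,(1+O(\epsilon^2)),\qquad
\artanh\frac BA=\frac{\varsigma\ell}{\psi}\,(1+O(\epsilon^2)).
\]
Moreover $n-y/2-L-1=(n-y/2)\varsigma+O(1/\epsilon)$. It follows that
\begin{align*}
\log\left|\frac{G^\circ(z)}{G^\circ(-1)}\right|
=-\Big(n-\frac y2\Big)\varsigma\ell\Big(\frac1\psi-1\Big)+\frac y2\log\frac1\psi+O(\kappa/\psi).
\end{align*}
The function $\kappa$ was chosen so that $\ell_j(1/\psi-1)=\epsilon\delta_j\log(1/\psi)+O(\epsilon^3)$. Hence, uniformly on $\gamma_j$,
\begin{align}
\label{descent}
\log\left|\frac{G_r^\circ(z)}{G_r^\circ(-1)}\right|
=\frac{\xi_r-\delta_j+o(1)}{p(1-p)\epsilon^2}\log\frac1\psi+O(1).
\end{align}
Since $\delta_{2r-1}>\xi_r>\delta_{2r}$, this gives decay for both $G_r^\circ(w)$ and $1/G_r^\circ(v)$.

\subsubsection{The boundary factor}

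Write $J(z)=(1-bz)(1+cz)(1-z^2)^{-1/2}J_1(z)$. Then
\begin{align*}
\log J_1(z)=\sum_{m\geq1}\frac{\beta_m(b)+(-1)^m\beta_m(c)}{m(1-t^m)}\,z^m,
\qquad
\beta_m(u)=\frac{t^{m/2}+t^m}2-(tu)^m .
\end{align*}
For $u=b$ and $u=c$, the hypotheses \eqref{hyp} give $0\leq1-t^{1/2}u\leq C(1-t)$. Hence $|\beta_m(u)|\leq Cm(1-t)t^{m/2}$. Using $m(1-t)/(1-t^m)\leq1+m(1-t)$, we find $|J_1'/J_1|\leq C/(1-t)$ on the unit disc. Thus
\begin{align}
\label{J1}
J_1(z)/J_1(-1)=\exp O\big(|z+1|/(1-t)\big).
\end{align}
On the contours we have the elementary bounds
\begin{align*}
\frac1C\leq\frac{|1+cz|}{\epsilon+|1-c|}\leq C\Big(1+\frac{|\vartheta|}\epsilon\Big),
\qquad
\frac\psi C\leq\frac{|1-z^2|}\epsilon\leq C\Big(1+\frac{|\vartheta|}\epsilon\Big).
\end{align*}
Also $|1-bz|$ is at most $2$. It is at least $1$ for $|\vartheta|\leq\pi/2$, and at least $\epsilon\psi/C$ elsewhere. With $J_*=(\epsilon+|1-c|)\epsilon^{-1/2}J_1(-1)$, these bounds and \eqref{J1} give
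\begin{align}
\label{Jbound}
|J(z)/J_*|^{\pm1}\leq C\psi^{-1}e^{C|\vartheta|/\epsilon}.
\end{align}

Now set $Y=\vartheta/\epsilon$, so that $|dz/z|\leq C\epsilon\,dY$. Combine \eqref{Ibound}, \eqref{descent}, \eqref{Jbound} and the last inequality of \eqref{kappa}. The integrand of \eqref{exact}, together with its measure, is bounded in modulus by
\begin{align}
\label{dominate}
\prod_zCe^{-Y^2/C}\,dY,
\end{align}
where $C$ does not depend on $\kk$ or on the position in the sequence. After division by $\prod_rk_r!^2$, this is integrable and summable over $\kk$.

\subsubsection{Limit of the integrand}

Fix $\kk$ and the values of $Y$, and put $z=-e^{-\epsilon Z}$. The contours converge to the $\Gamma_j$. Allowing for orientation, $dz/z$ becomes $\epsilon\,dZ$. With $\zeta=-\epsilon Z$,
\begin{align*}
\log\frac{G_r^\circ(z)}{G_r^\circ(-1)}
&=(L_r+1-n)\zeta+2n\artanh\Big(\varsigma\tanh\frac\zeta2\Big)-y_r\log\frac{1+ae^{-\zeta}}{1+a}
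\\
&=\frac{s_r}\epsilon\zeta-\frac{y_rp(1-p)}2\zeta^2-\frac{n\varsigma p(1-p)}3\zeta^3+O(\epsilon)
=f_r(Z)+o(1).
\end{align*}
By neutrality, $|\mu_r(\pm m)|\leq Cm\epsilon e^{Cm\epsilon}$. So the second sum in \eqref{split} is $O(\epsilon^2/(1-t)^2)$, which tends to $0$. The theta factors tend to $1$, since $|\Theta(e^y)-1|\leq\Theta(e^{|y|})-1\leq e^{|y|^2/2\hbar}-1$ by \eqref{theta}. The ratios of the factors $J_1$ tend to $1$ by \eqref{J1}, and so do the ratios of the factors $1-bz$. Thus all dependence on $t$ and $b$ disappears.

The first sum in \eqref{split} combines with the square roots in $J$ to give
\begin{align*}
\exp\Big(\sum_{m\geq1}\frac{\mu(m)^2}{2m}\Big)\prod_z(1-z^2)^{-e(z)/2}
=\prod_{z\prec z'}(1-zz')^{-e(z)e(z')}\prod_{r,i}\frac1{1-w_{r,i}^2}.
\end{align*}
The right hand side converges to $\prod_{Z\prec Z'}(Z+Z')^{-e(Z)e(Z')}\prod_{r,i}(2W_{r,i})^{-1}$. Furthermore
\begin{align*}
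\epsilon^{k_r}\Delta_r\to\det\left[\frac1{W_{r,i}-V_{r,j}}\right],\qquad
\epsilon^{k_1+\dots+k_d}\Delta\to\prod_{Z\prec Z'}(Z-Z')^{e(Z)e(Z')},\qquad
\frac{1+cw}{1+cv}\to\frac{W+\varpi}{V+\varpi}.
\end{align*}
The powers of $\epsilon$ are supplied by the measure, and we have recovered the integrand of \eqref{F}. By \eqref{dominate} and dominated convergence,
\begin{align}
\label{smoothed}
\EE\prod_{r=1}^d\phi_{L_r}(h(n-y_r))\longrightarrow\cF^\varpi(\xi;s).
\end{align}

\subsubsection{Removal of the smoothing}

Let $\mathsf h_r=\epsilon\big(h(n-y_r)-(2n-y_r)p-\log(1-t)/\hbar\big)$. The $r$-th factor in \eqref{smoothed} equals $1/(-(1-t)X;t)_\infty$, where
\begin{align*}
X=\exp\Big(\frac\hbar\epsilon\big(\mathsf h_r-s_r+O(\epsilon)\big)\Big).
\end{align*}
This factor lies between $e^{-X}$ and $1/(1+X)$, and $\hbar/\epsilon\to\infty$. For any $\delta>0$, the left hand side of \eqref{smoothed} therefore lies between
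\[
\PP(\mathsf h_r\leq s_r-\delta\text{ for all }r)-o(1)
\quad\text{and}\quad
\PP(\mathsf h_r\leq s_r+\delta\text{ for all }r)+o(1).
\]
As $\cF^\varpi$ is continuous in $s$, Theorem \ref{thm:limit} follows. \qed

\section{Half-line ASEP and the KPZ equation}
\label{sec:degen}

Both models are limits of the six-vertex model. Since Theorem \ref{thm:limit} allows $a$ and $t$ to vary, it transfers to them by a diagonal argument.

\subsection{Half-line ASEP}

Any rates $\alpha>0$ and $\gamma\geq0$ can be written as
\begin{align*}
\alpha=\frac{1-t}{(1-b)(1+c)},\qquad\gamma=bc\,\alpha,\qquad 0\leq b<1,\quad c\geq0 .
\end{align*}
Here $c$ and $-b$ are the roots of $\alpha X^2-(1-t-\alpha+\gamma)X-\gamma$. In particular, $1-c$ has the sign of $\alpha-\gamma-(1-t)/2$. Equation \eqref{ASEP-limit} is thus the case of fixed rates in the following result.

\begin{cor}
\label{cor:asep}
Put $\epsilon=(16/((1-t)\tau))^{1/3}$. Consider a sequence of rates and times satisfying \eqref{hyp}, and integers $y_r$ with $\epsilon^2y_r/8\to\xi_r$, where $\xi_1>\dots>\xi_d>0$. Then
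\begin{align*}
\PP\left(\frac{(1-t)\tau}4-\frac{y_r}2-N_{y_r}(\tau)\leq\frac{\log(1-t)}\hbar+\frac{s_r}\epsilon,\ \ 1\leq r\leq d\right)\longrightarrow\cF^\varpi(\xi;s).
\end{align*}
\end{cor}

\begin{proof}
We recall the standard degeneration (see \cite{bbcw,he}). Number the edges leaving the top of row $j$ starting from the corner, and regard the empty ones as particles. This defines a Markov chain with time $j$, started from the configuration with no particles.

Let $a\to1$ and put $\theta=(1-a^2)/(1-ta^2)$. If all paths turn and the corner preserves its input, the configuration does not change. In one step, each allowed jump to the right, jump to the left, injection and removal has probability $\theta+o(\theta)$, $t\theta+o(\theta)$, $\alpha\theta+o(\theta)$ and $\gamma\theta+o(\theta)$ respectively. With $m$ particles present, two or more moves have probability $O((m+1)^2\theta^2)$. For $n=\lfloor\tau/\theta\rfloor$, the number of injections is dominated by a binomial variable of bounded mean. Hence the variables $n-y-h(n-y)$ converge jointly in law to the $N_y(\tau)$.

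In this limit $p\to1/2$ and $n\varsigma\to(1-t)\tau/4$, so the two definitions of $\epsilon$ agree. Likewise $h(n-y)-(2n-y)p$ converges in law to $(1-t)\tau/4-y/2-N_y(\tau)$. For each member of the sequence, choose $a$ so close to $1$ that all of these errors tend to zero. Theorem \ref{thm:limit} and the continuity of $\cF^\varpi$ complete the proof.
\end{proof}

\subsection{Half-line KPZ equation}

Let $\mathcal Z(T,X)$, $X\geq0$, be the solution of the stochastic heat equation
\begin{align*}
\partial_T\mathcal Z=\tfrac12\partial_X^2\mathcal Z+\mathcal Z\dot W,\qquad
\partial_X\mathcal Z(T,0)=A\mathcal Z(T,0),\qquad\mathcal Z(0,\cdot)=\delta_0,
\end{align*}
where $\dot W$ is space-time white noise. Then $\log\mathcal Z$ is the narrow wedge solution of the half-line KPZ equation.

We use the following theorem of Parekh \cite{par}, which extends work of Corwin and Shen \cite{cs}. Fix $A\in\mathbb R$ and $T>0$, and consider the initially empty ASEP with
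\begin{align*}
t=e^{-2\sqrt\varepsilon},\qquad
\alpha=\frac{1-(1-A\varepsilon)\sqrt t}{1-t},\qquad
\gamma=t(1-\alpha),\qquad
\tau=\tfrac12e^{\sqrt\varepsilon}\varepsilon^{-2}T .
\end{align*}
Then as $\varepsilon\to0$, with $y=\lfloor X/\varepsilon\rfloor$,
\begin{align}
\label{parekh}
\varepsilon^{-1/2}\,t^{N_y(\tau)+y/2}\,e^{(1-\sqrt t)^2\tau}\ \Longrightarrow\ \mathcal Z(T,X),
\end{align}
jointly for finitely many $X$. Another convention for $\delta_0$ would change $\mathcal Z$ by a constant factor, which has no effect below.

\begin{cor}
\label{cor:kpz}
Let $T\to\infty$, with $A=A(T)$ bounded and $(T/2)^{1/3}(A+\frac12)\to\varpi\in(-\infty,\infty]$. Then for $\xi_1>\dots>\xi_d>0$,
\begin{align*}
\PP\left(\frac{\log\mathcal Z(T,2^{1/3}\xi_rT^{2/3})+T/24}{(T/2)^{1/3}}\leq s_r,\ \ 1\leq r\leq d\right)\longrightarrow\cF^\varpi(\xi;s).
\end{align*}
\end{cor}

\begin{proof}
The rates above correspond to $b=t$ and $c=(1-\alpha)/\alpha$. Take $y=\lfloor2^{1/3}\xi T^{2/3}/\varepsilon\rfloor$. As $\varepsilon\to0$ with $T$ fixed,
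\begin{align*}
\frac\hbar\epsilon\to(T/2)^{1/3},\qquad
\frac{1-c}\hbar\to A+\frac12,\qquad
\frac{\epsilon^2y}8\to\xi,\qquad
(1-\sqrt t)^2\tau-\frac{\hbar(1-t)\tau}4\to-\frac T{24}.
\end{align*}
The logarithm of the left hand side of \eqref{parekh} therefore equals
\begin{align*}
\hbar\left(\frac{(1-t)\tau}4-\frac y2-N_y(\tau)\right)-\log(1-t)-\frac T{24}+\log2+o(1).
\end{align*}
For each $T$, choose $\varepsilon$ so small that these limits and \eqref{parekh} hold with errors that vanish as $T\to\infty$. The resulting sequence of exclusion processes satisfies \eqref{hyp}. Corollary \ref{cor:asep} and the continuity of $\cF^\varpi$ give the result.
\end{proof}

\begin{rmk}
Theorem \ref{thm:exact} holds at all positions, but the asymptotic analysis needs $\xi_d>0$, because the last contour must pass between the critical point and the unit circle. We have not treated the joint law with the boundary point itself, the low density phase (fixed $c>1$), or convergence in a space of functions.
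\end{rmk}

\begin{thebibliography}{99}

\bibitem{bbcs} J.~Baik, G.~Barraquand, I.~Corwin and T.~Suidan, Pfaffian Schur processes and last passage percolation in a half-quadrant, \emph{Ann. Probab.} 46 (2018).

\bibitem{br} J.~Baik and E.~M.~Rains, The asymptotics of monotone subsequences of involutions, \emph{Duke Math. J.} 109 (2001).

\bibitem{bbc} G.~Barraquand, A.~Borodin and I.~Corwin, Half-space Macdonald processes, \emph{Forum Math. Pi} 8 (2020).

\bibitem{bbcw} G.~Barraquand, A.~Borodin, I.~Corwin and M.~Wheeler, Stochastic six-vertex model in a half-quadrant and half-line open asymmetric simple exclusion process, \emph{Duke Math. J.} 167 (2018).

\bibitem{bcd} G.~Barraquand, I.~Corwin and S.~Das, KPZ exponents for the half-space log-gamma polymer, preprint (2023).

\bibitem{bwz} D.~Betea, M.~Wheeler and P.~Zinn-Justin, Refined Cauchy/Littlewood identities and six-vertex model partition functions: II. Proofs and new conjectures, \emph{J. Algebraic Combin.} 42 (2015).

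\bibitem{bor07} A.~Borodin, Periodic Schur process and cylindric partitions, \emph{Duke Math. J.} 140 (2007).

\bibitem{bor18} A.~Borodin, Stochastic higher spin six vertex model and Macdonald measures, \emph{J. Math. Phys.} 59 (2018).

\bibitem{bc} A.~Borodin and I.~Corwin, Macdonald processes, \emph{Probab. Theory Related Fields} 158 (2014).

\bibitem{cs} I.~Corwin and H.~Shen, Open ASEP in the weakly asymmetric regime, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{ds} S.~Das and C.~Serio, The half-space KPZ line ensemble and its scaling limit, preprint (2025).

\bibitem{dim} E.~Dimitrov, Two-point convergence of the stochastic six-vertex model to the Airy process, \emph{Comm. Math. Phys.} 398 (2023).

\bibitem{dy} E.~Dimitrov and Z.~Yang, Half-space Airy line ensembles, preprint (2025).

\bibitem{fg} I.~Fischer and M.~Gangl, Two Littlewood identities for fully inhomogeneous spin Hall--Littlewood symmetric rational functions, arXiv:2603.29836.

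\bibitem{fro} G.~Frobenius, \"Uber die elliptischen Funktionen zweiter Art, \emph{J. Reine Angew. Math.} 93 (1882).

\bibitem{gk} S.~Gavrilova and S.~Korotkikh, Reflection equations and Littlewood identities for spin Hall--Littlewood and $q$-Whittaker functions, arXiv:2610.36644.

\bibitem{he} J.~He, Boundary current fluctuations for the half-space ASEP and six-vertex model, \emph{Proc. London Math. Soc.} 128 (2024).

\bibitem{ims} T.~Imamura, M.~Mucciconi and T.~Sasamoto, Solvable models in the KPZ class: approach through periodic and free boundary Schur measures, preprint (2022).

\bibitem{mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd edition, Oxford University Press, 1995.

\bibitem{ons} L.~Onsager, Electrostatic interaction of molecules, \emph{J. Phys. Chem.} 43 (1939).

\bibitem{par} S.~Parekh, The KPZ limit of ASEP with boundary, \emph{Comm. Math. Phys.} 365 (2019).

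\bibitem{rai} E.~M.~Rains, Multivariate quadratic transformations and the interpolation kernel, \emph{SIGMA} 14 (2018).

\bibitem{si} T.~Sasamoto and T.~Imamura, Fluctuations of the one-dimensional polynuclear growth model in half-space, \emph{J. Stat. Phys.} 115 (2004).

\bibitem{skl} E.~K.~Sklyanin, Boundary conditions for integrable quantum systems, \emph{J. Phys. A} 21 (1988).

\bibitem{war} S.~O.~Warnaar, Bisymmetric functions, Macdonald polynomials and $\mathfrak{sl}_3$ basic hypergeometric series, \emph{Compos. Math.} 144 (2008).

\end{thebibliography}

\end{document}
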